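\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[hmargin=3cm,vmargin=3.5cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\nb}{\nabla}
\newcommand{\pr}{\partial}
\newcommand{\de}{\delta}
\newcommand{\vt}{\vartheta}
\newcommand{\ep}{\varepsilon}
\newcommand{\tf}{\mathring{\nabla}^2}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\title{On Gaussian fluctuations and the size of chaos for SQG point vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a central limit theorem for the point vortex approximation of the SQG equation, with no noise and no regularization of the kernel, for independent vortices drawn from any Schwartz probability density. SQG is the first member of the mSQG family for which the existing estimates do not give such a theorem, and our result extends to a range of more singular equations. When the logarithm of the density has bounded Hessian, we also show that the relative entropy of $N$ SQG vortices with respect to the mean-field law is $O(\log N)$, and that this order is attained unless the density is a radial Gaussian. The proofs combine the symmetrized form of the nonlinearity and a bound of Isett and Ma with a one-sided exponential estimate for nonnegative pair interactions.
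\end{abstract}

\tableofcontents

\section{Introduction}

The mSQG equations on $\R^2$ are the active scalar equations
\begin{equation}\label{eq:msqg}
\pr_t\theta+u\cdot\nb\theta=0,\qquad u=\nb^\perp (g*\theta),\qquad g(x)=c_\de|x|^{-2\de},
\end{equation}
where $0<\de<1$ and $g$ is the kernel of $(-\Delta)^{-1+\de}$. The value $\de=1/2$ gives the SQG equation, and $\de=0$ corresponds to 2D Euler. The particle model for \eqref{eq:msqg} is the point vortex system
\begin{equation}\label{eq:vortex}
\dot x_i=\frac1N\sum_{j\neq i}K(x_i-x_j),\qquad K=\nb^\perp g,\qquad i=1,\dots,N.
\end{equation}
The Hamiltonian $\sum_{i\ne j}g(x_i-x_j)$ is conserved and prevents collisions. Thus \eqref{eq:vortex} defines a global, volume preserving flow on configurations of distinct points.

Throughout the paper, $\theta_0$ is a probability density in the Schwartz class, and $\theta$ is a solution of \eqref{eq:msqg} with this datum that belongs to $C([0,T];H^k)$ for every $k$. Such a solution exists and is unique for short times \cite{CMT,CCCGW}, and we place no smallness condition on $T$. The points $x_i(0)$ are independent with law $\theta_0$. They are the only source of randomness. We set
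\[
\nu_t=\frac1N\sum_{i}\boldsymbol{\delta}_{x_i(t)}-\theta_t,\qquad \xi_N(t,\varphi)=\sqrt N\,\langle\nu_t,\varphi\rangle .
\]

\begin{defn}
The density $\theta_0$ is {\bf log-regular} if $\theta_0>0$ and $\nb^2\log\theta_0\in L^\infty$.
\end{defn}

The convergence $\nu_t\to0$ is a theorem of Duerinckx \cite{Due16} and Serfaty \cite{Ser}. Our first theorem concerns the next order. A quantitative version appears as Theorem~\ref{thm:precise} below.

\begin{thm}[Central limit theorem]\label{thm:clt}
For the SQG equation and every Schwartz probability density $\theta_0$, the field $\xi_N$ converges in law on $[0,T]$ to a Gaussian solution of the equation obtained by linearizing \eqref{eq:msqg} around $\theta$. The same holds for all $0<\de<3/5$, and for all $0<\de<2/3$ if $\theta_0$ is log-regular.
\end{thm}

For smooth forces, theorems of this kind go back to Braun and Hepp \cite{BH}; see also \cite{Due21}. Wang, Zhao and Zhu \cite{WZZ} treated singular kernels including that of 2D Euler, and \cite{HZZ} treats singular kinetic systems with noise. Fluctuations at or near equilibrium are studied in \cite{FS,GR,DJ}. To our knowledge, no central limit theorem for \eqref{eq:vortex} away from equilibrium was available for any $\de\geq1/2$.

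The difficulty lies in a single term. For a symmetric kernel $w$ and a probability measure $\vt$, define
\begin{equation}\label{eq:Q}
Q^\vt[w]=\frac1N\sum_{i\ne j}w(x_i,x_j)-2\sum_i\int w(x_i,y)\,d\vt(y)+N\iint w\,d\vt\,d\vt .
\end{equation}
We write $Q_t[w]$ when $\vt=\theta_t$ and $x_i=x_i(t)$, so that $Q_t[w]=N\iint_{x\neq y}w\,d\nu_t\,d\nu_t$. The fluctuations satisfy the linearized equation, tested against $\phi$, up to the error $N^{-1/2}Q_t[h_\phi]$, where
\[
h_\phi(x,y)=\tfrac12\big(\nb\phi(x)-\nb\phi(y)\big)\cdot K(x-y).
\]
We call $Q_t[h_\phi]$ the {\bf stress}. The sharp form of the modulated energy method bounds its mean size by $O(N^\de)$; see \cite{RS,HCRS} and the survey \cite{Ros}. This suffices for a central limit theorem when $\de<1/2$. We understand that this consequence is part of work announced by Huang, Rosenzweig and Serfaty, and we claim no novelty for Theorem~\ref{thm:clt} in that range.

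For SQG the bound $O(N^{1/2})$ is exactly as large as the fluctuations. At the same value of $\de$ the kernel $h_\phi$ stops being square integrable. Square integrability underlies the duality method of \cite{BDJ} and defines the Hilbert--Schmidt regime in which \cite{DGR} obtains sharp rates for diffusive systems. (For another recent approach to the limit $\nu_t\to0$, see \cite{NS}.) Our next theorem improves the power $N^\de$. Let
\[
\RR_N=\begin{cases}1,&0<\de<1/2,\\ 1+\log N,&\de=1/2,\\ N^{2-1/\de},&1/2<\de<1,\end{cases}
\qquad\qquad p_\de=\max\Big\{\frac13,\ \frac{3\de-1}{1+\de}\Big\},
\]
and let $\tf\phi=\nb^2\phi-\frac12(\Delta\phi) I$. Note that $2-1/\de<\de$ and $p_\de<\de$ for $1/2\le\de<1$.

\begin{thm}[Stress bound]\label{thm:stress}
Let $0<\de<1$, let $t\in[0,T]$, and let $\phi\in C^2(\R^2)$ have bounded Hessian.
\begin{enumerate}
\item[(a)] If $\theta_0$ is log-regular, then $\E|Q_t[h_\phi]|\le C\,\RR_N\,\|\tf\phi\|_{L^\infty}$.
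\item[(b)] For general $\theta_0$ and any $p>p_\de$, we have $\E|Q_t[h_\phi]|\le C_p\,N^p\,\|\nb^2\phi\|_{L^\infty}$.
\end{enumerate}
\end{thm}

The proof of part (b) uses an estimate of Isett and Ma \cite{IM}. They write the mSQG nonlinearity as the double divergence of a trace-free tensor whose $L^1$ norm is controlled by the Hamiltonian, and they extend it to test functions that merely have bounded Hessian. Like their estimate, the pointwise bound on $h_\phi$ in Lemma~\ref{lem:kernel} can be read as a positivity statement: \emph{the Hamiltonian plus or minus a small multiple of the stress is again a repulsive interaction.} The stress is then controlled by the Hamiltonian and by the \emph{lower} tails of two repulsive energies. Upper tails would be useless here, since a single close pair makes their exponential moments infinite. Lower tails obey the following estimate, which requires no square integrability and no sign of a Fourier transform.

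\begin{thm}[One-sided exponential estimate]\label{thm:exp}
Let $x_1,\dots,x_N$ be independent with law $\vt$. Let $w\geq0$ be a symmetric measurable kernel with $\sup_x\int w(x,y)\,d\vt(y)\le10^{-3}$. Then
\[
\log\E\, e^{-Q^\vt[w]}\le 1+256\iint\min\{w^2,Nw\}\,d\vt\,d\vt .
\]
\end{thm}

The model for this theorem is the large deviation estimate of Jabin and Wang \cite{JW} for bounded kernels. Bounds on the partition functions of logarithmic and Riesz gases are proved in \cite{DG,DGR}. The strategy of applying Gr\"onwall's inequality to a sum of relative entropy and modulated energy is due to Bresch, Jabin and Wang \cite{BJW}. In their setting the relative weight of the two terms is fixed by the noise. Here there is no noise, and we are free to choose the weight.

Let $f_N(t)$ be the joint density of the vortices, and let $H(t)=\int f_N\log(f_N/\theta_t^{\otimes N})$ be the relative entropy. The proof of Theorem~\ref{thm:stress} also gives the following.

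\begin{thm}[Size of chaos]\label{thm:entropy}
If $0<\de<1$ and $\theta_0$ is log-regular, then
\[
H(t)\le C\,\RR_N\int_0^t\|\tf\log\theta_\tau\|_{L^\infty}\,d\tau\qquad\text{for }t\in[0,T].
\]
Consequently the joint density of any $k$ vortices is within $C\sqrt{k\RR_N/N}$ of $\theta_t^{\otimes k}$ in $L^1$.
\end{thm}

The trace-free Hessian vanishes exactly on the span of $1,x_1,x_2,|x|^2$, whose integrals are the mean, impulse and angular momentum studied in \cite{IM}. The densities whose logarithm lies in this span are the radial Gaussians, centered at any point. Our next theorem shows that for every other log-regular density the logarithm in the SQG bound is really present. So the $O(1)$ entropy bound, which holds for all $\de<1/2$, fails at SQG even though the central limit theorem survives.

\begin{thm}[Sharpness for SQG]\label{thm:sharp}
Let $\de=1/2$ and let $\theta_0$ be log-regular. If $\theta_0$ is a radial Gaussian, then $H\equiv0$. Otherwise there are $c,t_0>0$ such that
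\[
\liminf_{N\to\infty}\frac{H(t)}{\log N}\geq c\,t^2\qquad\text{for }0<t\le t_0 .
\]
\end{thm}

We now give the precise form of Theorem~\ref{thm:clt}. The dual of the linearized equation is
\begin{equation}\label{eq:dual}
\pr_\tau\phi+\LL_\tau\phi=0,\qquad \LL_\tau\phi=u_\tau\cdot\nb\phi-g*(\nb^\perp\theta_\tau\cdot\nb\phi).
\end{equation}
For $\tau\le t$, let $P_{\tau,t}\varphi$ be the value at time $\tau$ of the solution that equals $\varphi$ at time $t$. It is constructed in Lemma~\ref{lem:dual}.

\begin{thm}\label{thm:precise}
Let $0<\de<1$. Put $\mathcal E_N=\RR_N$ if $\theta_0$ is log-regular, and $\mathcal E_N=N^p$ with $p>p_\de$ otherwise. For every $\varphi\in\Sch(\R^2)$,
\begin{equation}\label{eq:lin}
\E\sup_{0\le t\le T}\big|\xi_N(t,\varphi)-\xi_N(0,P_{0,t}\varphi)\big|\le C N^{-1/2}\mathcal E_N\|\varphi\|_{H^6}.
\end{equation}
In the ranges of Theorem~\ref{thm:clt}, for any real $\varphi_1,\dots,\varphi_m\in\Sch(\R^2)$, the process $(\xi_N(\cdot,\varphi_j))_{j\le m}$ converges in law in $C([0,T];\R^m)$ to the centered Gaussian process with covariance
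\[
\E\,\xi(t,\varphi)\,\xi(t',\varphi')=\operatorname{Cov}_{\theta_0}\big(P_{0,t}\varphi,\,P_{0,t'}\varphi'\big).
\]
\end{thm}

We do not obtain a central limit theorem for $\de\geq2/3$, nor for $\de\geq 3/5$ without log-regularity, and we do not claim that these thresholds are optimal. For $\de>1/2$, the quantity $\RR_N$ is comparable to the expected number of pairs at distance less than $N^{-1/(2\de)}$. Passing $\de=2/3$ seems to require using the fast rotation of such pairs, which our proof ignores.

\subsection{Organization of the paper}

Section~\ref{sec:stress} derives the stress form of the vortex system and the evolution of the entropy and the Hamiltonian. Section~\ref{sec:exp} proves Theorem~\ref{thm:exp} and can be read independently. Theorems~\ref{thm:stress} and~\ref{thm:entropy} are proved in Section~\ref{sec:bound}, Theorems~\ref{thm:clt} and~\ref{thm:precise} in Section~\ref{sec:clt}, and Theorem~\ref{thm:sharp} in Section~\ref{sec:sharp}. The Appendix collects the regularity properties of $\theta$ and of the dual equation.

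\subsection{Notation and basic inequalities}

We write $x^\perp=(-x_2,x_1)$, $\langle x\rangle=(1+|x|^2)^{1/2}$ and $y_-=\max\{-y,0\}$. Matrices carry the operator norm. The space $\Sch_0$ consists of Schwartz functions whose Fourier transform has compact support away from the origin. A function such as $g$ is regarded as the kernel $g(x-y)$, and singular kernels are set to zero on the diagonal. Constants may depend on $\de$, $T$ and $\theta$, but not on $N$, $t$ or the test function.

We use three standard facts about the relative entropy $H(f|\bar f)$ of probability densities \cite[Chapter 4]{BLMbook}. For any function $G\geq0$ and any event $\mathcal A$,
\begin{align}
\int G\,f&\le H(f|\bar f)+\log\int e^G\,\bar f,\label{eq:DV}\\
H(f|\bar f)&\geq f(\mathcal A)\log\frac1{\bar f(\mathcal A)}-\log2 .\label{eq:event}
\end{align}
If $f$ is a symmetric density of $N$ points with $k$-point marginal $f^{(k)}$, then
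\begin{equation}\label{eq:pinsker}
\|f^{(k)}-\vt^{\otimes k}\|_{L^1}^2\le \frac{2}{\lfloor N/k\rfloor}\,H(f|\vt^{\otimes N}).
\end{equation}

\section{The stress form of the vortex system}\label{sec:stress}

\subsection{The stress kernel}

Let $z=x-y$ and $e=z/|z|$. Since $K(z)=-2\de\, g(z)e^\perp/|z|$ and $e\cdot e^\perp=0$, we have
\begin{equation}\label{eq:hform}
h_\phi(x,y)=-\de\,g(z)\int_0^1\tf\phi(y+\sigma z)[e,e^\perp]\,d\sigma .
\end{equation}
Thus $\iint h_\phi\,d\nu\,d\nu$ is the pairing of $\tf\phi$ with a trace-free tensor that is spread along the segments joining pairs of points. This is a physical space version of the double divergence form in \cite[Theorem 11]{IM}. The symmetrized kernel itself goes back to Delort \cite{Del} and Schochet \cite{Sch}.

\begin{lem}\label{lem:kernel}
Let $\phi\in C^2$ have bounded Hessian. Then $|h_\phi|\le\|\tf\phi\|_{L^\infty}\,g$ pointwise, and for real $\vt\in\Sch$,
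\begin{equation}\label{eq:IM}
\Big|\iint h_\phi(x,y)\vt(x)\vt(y)\,dx\,dy\Big|\le C\|\nb^2\phi\|_{L^\infty}\|\vt\|_{\dot H^{-1+\de}}^2 .
\end{equation}
\end{lem}

\begin{proof}
The pointwise bound follows from \eqref{eq:hform}. Theorem 4 of \cite{IM} states that
\[
\Big|\int\phi\,\nb^\perp(g*\vt)\cdot\nb\vt\,dx\Big|\le C\|\tf\phi\|_{L^\infty}\|\vt\|^2_{\dot H^{-1+\de}}\qquad\text{for }\phi\in\Sch,\ \vt\in\Sch_0 .
\]
After integrating by parts and symmetrizing, this gives \eqref{eq:IM} for such $\phi$ and $\vt$. By the pointwise bound and the Hardy--Littlewood--Sobolev inequality, both sides of \eqref{eq:IM} are continuous in $\vt\in L^{2/(2-\de)}$, and $\Sch_0$ is dense in that space.

For general $\phi$, subtract an affine function so that $\phi(0)=0$ and $\nb\phi(0)=0$. This does not change $h_\phi$. Mollify at scale $1/n$ and cut off at scale $n$. The Hessians remain bounded by $C\|\nb^2\phi\|_{L^\infty}$ and the gradients converge pointwise, so dominated convergence applies.
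\end{proof}

With the full Hessian on the right, \eqref{eq:IM} is also a case of the commutator estimates of \cite{Ser,NRS}.

\subsection{Testing the equation}

\begin{lem}\label{lem:test}
Let $\phi(t,x)$ be $C^1$, and $C^2$ in $x$, with $\nb^2\phi$ bounded and $|\phi|+|\pr_t\phi|\le C\langle x\rangle^2$. Along every solution of \eqref{eq:vortex},
\begin{equation}\label{eq:test}
\frac d{dt}\,N\langle\nu_t,\phi\rangle=N\langle\nu_t,\pr_t\phi+\LL_t\phi\rangle+Q_t[h_\phi].
\end{equation}
\end{lem}

\begin{proof}
Replace $g$ by $c_\de(|x|^2+\ep^2)^{-\de}$, integrate by parts, and let $\ep\to0$ by dominated convergence. This gives
\[
2\int h_\phi(x,y)\theta(y)\,dy=\LL\phi(x),\qquad \iint h_\phi\,\theta\otimes\theta=\int\theta\,u\cdot\nb\phi .
\]
Let $\mu=\nu+\theta$ be the empirical measure. Since $K$ is odd,
\[
\frac d{dt}\langle\mu,\phi\rangle=\langle\mu,\pr_t\phi\rangle+\iint_{x\neq y}h_\phi\,d\mu\,d\mu .
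\]
The same identity holds with $\theta$ in place of $\mu$. Subtract the two and expand $\mu=\nu+\theta$.
\end{proof}

\subsection{The Hamiltonian and the entropy}

The evolution of both quantities is obtained from \eqref{eq:test}, by testing with the stream function $\Psi=g*\theta$ and with the logarithm of a reference density. Write $E(t)=\E\,Q_t[g]$.

\begin{lem}\label{lem:evol}
We have
\begin{equation}\label{eq:E}
E(t)=E(0)-2\int_0^t\E\,Q_\tau[h_\Psi]\,d\tau,\qquad E(0)\le0 .
\end{equation}
Let $\bar\theta$ be a smooth positive probability density transported by $u$, and suppose that $\bar\psi=\log\bar\theta$ has bounded Hessian on $[0,T]\times\R^2$. Then $\bar H(t)=H(f_N(t)|\bar\theta_t^{\otimes N})$ satisfies
\begin{equation}\label{eq:H}
\bar H(t)=\bar H(0)-\int_0^t\E\,Q_\tau[h_{\bar\psi}]\,d\tau+N\int_0^t\E\langle\nu_\tau,g*q\rangle\,d\tau,\qquad q=\nb^\perp\theta\cdot\nb\bar\psi .
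\end{equation}
For fixed $N$, the functions $E$ and $\bar H$ are bounded on $[0,T]$.
\end{lem}

\begin{proof}
If $|w|\le g$, then $|Q_t[w]|\le \frac1N\sum_{i\ne j}g(x_i-x_j)+CN$. The right side is conserved and has finite expectation. This justifies the uses of Fubini's theorem below and gives the last assertion.

We have $u\cdot\nb\Psi=0$ and
\[
\pr_t\Psi=-g*(\nb^\perp\Psi\cdot\nb\theta)=g*(\nb^\perp\theta\cdot\nb\Psi).
\]
Hence $\pr_t\Psi+\LL\Psi=0$. In the identity
\[
Q_t[g]=\frac1N\sum_{i\neq j}g(x_i-x_j)-N\langle\theta,\Psi\rangle-2N\langle\nu_t,\Psi\rangle,
\]
the first two terms on the right are conserved. So \eqref{eq:test} gives the identity in \eqref{eq:E}. By independence, $E(0)=-\iint g\,\theta_0\otimes\theta_0\le0$.

Let $X_t=(x_i(t))_{i\le N}$. The flow preserves volume, so $f_N(t,X_t)=\theta_0^{\otimes N}(X_0)$. Also $\int\theta\bar\psi$ is constant in time, because both factors are transported by $u$. Therefore
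\[
\log\frac{f_N(t)}{\bar\theta_t^{\otimes N}}(X_t)=\log\frac{\theta_0^{\otimes N}}{\bar\theta_0^{\otimes N}}(X_0)+N\langle\nu_0,\bar\psi_0\rangle-N\langle\nu_t,\bar\psi_t\rangle .
\]
Since $\pr_t\bar\psi+\LL\bar\psi=-g*q$, equation \eqref{eq:H} follows from \eqref{eq:test} on taking expectations.
\end{proof}

\section{The one-sided exponential estimate}\label{sec:exp}

In this section we prove Theorem~\ref{thm:exp}. We use a standard decoupling \cite{dlPG}, followed by the entropy method of Boucheron, Lugosi and Massart \cite{BLM}. The sign of $w$ enters in both steps. Let $\kappa=10^{-3}$ and set
\[
a(x)=\int w(x,y)\,d\vt(y)\in[0,\kappa],\qquad \bar a=\int a\,d\vt,\qquad \tilde w(x,y)=w(x,y)-a(x)-a(y)+\bar a .
\]
Then $\tilde w$ has mean zero in each variable and $\tilde w\geq w-2\kappa$. Moreover
\begin{equation}\label{eq:QU}
Q^\vt[w]=U-\frac2N\sum_ia(x_i)+\bar a\geq U-2\kappa,\qquad U=\frac1N\sum_{i\neq j}\tilde w(x_i,x_j).
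\end{equation}

\subsection{Decoupling}

For $I\subseteq\{1,\dots,N\}$ let $V(x)=\frac1N\sum_{j\notin I}\tilde w(x,x_j)$. The average of $4\sum_{i\in I}V(x_i)$ over all subsets $I$ equals $U$. By Jensen's inequality,
\[
\E\,e^{-U}\le\max_I\ \E\prod_{i\in I}e^{-4V(x_i)} .
\]
Fix $I$ and condition on $(x_j)_{j\notin I}$. We have $\int V\,d\vt=0$ and, since $w\ge0$, also $V\geq-2\kappa\geq-1/4$. Define the convex, $2$-Lipschitz, $C^1$ function
\[
m(v)=\begin{cases}v^2,&|v|\le1,\\ 2|v|-1,&|v|>1.\end{cases}
\]
Then $e^{-4v}\le1-4v+16\,m(v)$ for $v\geq-1/4$. Integrating out the variables $x_i$, $i\in I$, gives
\begin{equation}\label{eq:Z}
\E\prod_{i\in I}e^{-4V(x_i)}\le\E\Big(1+\frac{16Z}N\Big)^{|I|}\le\E\,e^{16Z},\qquad Z=N\int m(V)\,d\vt .
\end{equation}
The variable $Z$ is bounded, because $\int|V|\,d\vt\le4\kappa$.

\subsection{A self-bounding property}

For $j\notin I$, let $Z_j'$ be the value of $Z$ when $x_j$ is replaced by an independent copy $x_j'$. Let $\E'$ denote expectation over the copies. By convexity of $m$,
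\[
Z-Z_j'\le\int|m'(V(x))|\,\big(w(x,x_j)+w(x,x_j')+\kappa\big)\,d\vt(x).
\]
The factor in parentheses has integral at most $3\kappa$. We apply Cauchy--Schwarz, sum over $j\notin I$, and use $\sum_{j\notin I}w(x,x_j)\le N(V(x)+2\kappa)$. The result is
\begin{equation}\label{eq:self}
\sum_{j\notin I}\E'(Z-Z_j')_+^2\le3\kappa N\int m'(V)^2\,(V+4\kappa)\,d\vt\le24\kappa Z .
\end{equation}
The last step uses the elementary inequality $m'(v)^2(|v|+1)\le8m(v)$.

Write $\operatorname{Ent}(Y)=\E\, Y\log Y-\E Y\log\E Y$. If $F'$ is an independent copy of a bounded variable $F$, then Jensen's inequality gives
\[
\operatorname{Ent}(e^F)\le\operatorname{Cov}(F,e^F)=\E\,(F-F')_+(e^F-e^{F'})\le\E\,(F-F')_+^2e^F .
\]
We apply this in each variable and use the subadditivity of $\operatorname{Ent}$ over independent variables \cite[Theorem 4.10]{BLMbook}. By \eqref{eq:self},
\[
\operatorname{Ent}(e^{\lambda Z})\le24\kappa\lambda^2\,\E\, Ze^{\lambda Z}\qquad\text{for }\lambda>0 .
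\]
For $G(\lambda)=\log\E e^{\lambda Z}$ this reads $(G/\lambda)'\le24\kappa G'$. Integrating from $0$ gives $G(\lambda)/\lambda\le\E Z+24\kappa G(\lambda)$. Since $16\cdot24\kappa<1/2$, we conclude that
\begin{equation}\label{eq:herbst}
\log\E\,e^{16Z}\le32\,\E Z .
\end{equation}

\subsection{The mean}

Split $w=w_1+w_2$ with $w_1=w\mathbf 1_{w\le N}$, and split $V=V_1+V_2$ accordingly. Then $m(V)\le V_1^2+2|V_2|$. The terms of $V_1(x)$ are independent and centered, and double centering does not increase the $L^2$ norm. Hence
\[
\E\int V_1^2\,d\vt\le\frac1N\iint w_1^2\,d\vt\,d\vt,\qquad \E\int|V_2|\,d\vt\le4\iint w_2\,d\vt\,d\vt .
\]
It follows that $\E Z\le8\iint\min\{w^2,Nw\}\,d\vt\,d\vt$. Together with \eqref{eq:QU}, \eqref{eq:Z} and \eqref{eq:herbst}, this proves Theorem~\ref{thm:exp}.\qed

\section{Bounding the stress}\label{sec:bound}

We will use Theorem~\ref{thm:exp} in the following form. Let $\vt$ be a probability density, let $w$ satisfy the hypotheses of the theorem, and let $f$ be any density of $N$ points. Since $e^{y_-}\le1+e^{-y}$, inequality \eqref{eq:DV} gives
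\begin{equation}\label{eq:lower}
\int\big(Q^\vt[w]\big)_-\,f\le H(f|\vt^{\otimes N})+2+256\iint\min\{w^2,Nw\}\,\vt\otimes\vt .
\end{equation}
Splitting the integral at $|x-y|=M^{-1/(2\de)}$ and at $|x-y|=1$, we also find
\begin{equation}\label{eq:RN}
\iint\min\{g^2,Mg\}\,\vt\otimes\vt\le C(1+\|\vt\|_{L^\infty})\,\RR_M\qquad\text{for real }M\geq1 .
\end{equation}

\subsection{Log-regular densities}\label{sec:logreg}

Here we prove Theorem~\ref{thm:stress}(a) and Theorem~\ref{thm:entropy}. By Lemma~\ref{lem:theta}, the Hessians of $\psi=\log\theta$ and $\Psi$ are bounded on $[0,T]\times\R^2$. Fix $\lambda\in(0,1/2]$ with $2\lambda\sup_t\|g*\theta_t\|_{L^\infty}\le10^{-3}$.

Let $h$ be a symmetric kernel with $|h|\le g$. The kernels $w_\pm=\lambda(g\pm h)$ satisfy $0\le w_\pm\le2\lambda g$, and
\[
\lambda|Q_t[h]|\le\lambda Q_t[g]+(Q_t[w_+])_-+(Q_t[w_-])_- .
\]
By \eqref{eq:lower} and \eqref{eq:RN} there is a constant $C_0$ such that
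\[
\lambda\,\E|Q_t[h]|\le\FF(t):=\lambda E(t)+2H(t)+C_0\RR_N .
\]
In view of Lemma~\ref{lem:kernel}, this yields
\begin{equation}\label{eq:stressF}
\E|Q_t[h_\phi]|\le\lambda^{-1}\|\tf\phi\|_{L^\infty}\,\FF(t).
\end{equation}

Now apply Lemma~\ref{lem:evol} with $\bar\theta=\theta$. In this case $q=0$ and $H(0)=0$, so
\[
\FF(t)\le C_0\RR_N+\frac2\lambda\int_0^t\big(\lambda\|\tf\Psi_\tau\|_{L^\infty}+\|\tf\psi_\tau\|_{L^\infty}\big)\FF(\tau)\,d\tau .
\]
Gr\"onwall's inequality gives $\FF\le C\RR_N$. Then \eqref{eq:stressF} is Theorem~\ref{thm:stress}(a). Inserting this bound in \eqref{eq:H} gives the entropy estimate of Theorem~\ref{thm:entropy}, and \eqref{eq:pinsker} gives the statement about marginals.\qed

\subsection{General densities}

When $\theta$ vanishes we must regularize $\log\theta$, and the regularization has a large Hessian. To compensate, we give the entropy a small weight. This is affordable only for the short range part of the interaction, so we use \eqref{eq:IM} for the long range part. The splitting of a potential into a positive definite part and a nonnegative remainder is a familiar device in the modulated energy method \cite{Ser,HCRS}. For $0<r\le1$ let
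\[
g^\sharp(z)=c_\de(|z|+r)^{-2\de},\qquad \omega=g-g^\sharp .
\]
The function $\omega(z)$ is comparable to $|z|^{-2\de}\min\{1,r/|z|\}$, uniformly in $r$.

\begin{lem}\label{lem:split}
There is a constant $C_*$ with the following property. If $\phi\in C^2$, $\|\nb^2\phi\|_{L^\infty}\le1$ and $0<r\le1$, then there are symmetric kernels $w_\pm$ with $0\le w_\pm\le2C_*\omega$ such that, for every configuration of distinct points,
\[
|Q_t[h_\phi]|\le C_*Q_t[g]+(Q_t[w_+])_-+(Q_t[w_-])_-+Cr^{-2\de}.
\]
\end{lem}

\begin{proof}
Let $\eta_r$ be a standard even mollifier supported in $|x|\le r$. Let $h^r$ be the convolution of $h_\phi$ with $\eta_r$ in both variables. Then $|h^r|\le Cr^{-2\de}$ everywhere. Since $|\nb_{x,y}h_\phi|\le C|x-y|^{-1-2\de}$, we also have $|h_\phi-h^r|\le Cr|x-y|^{-1-2\de}$ for $|x-y|>4r$. Hence, for $C_*$ large,
\begin{equation}\label{eq:short}
|h_\phi-h^r|\le C_*\,\omega\qquad\text{off the diagonal.}
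\end{equation}

Next we write $g^\sharp(z)=c\int_0^\infty e^{-\lambda r}e^{-\lambda|z|}\lambda^{2\de-1}\,d\lambda$. The Fourier transform of $e^{-\lambda|z|}$ is the positive function $2\pi\lambda(\lambda^2+|\zeta|^2)^{-3/2}$. Keeping only $\lambda\le\min\{|\zeta|,1/r\}$, we get
\[
\widehat{g^\sharp}(\zeta)\geq c\,|\zeta|^{2\de-2}(1+r|\zeta|)^{-1-2\de}\geq c'\,|\zeta|^{2\de-2}|\widehat{\eta_r}(\zeta)|^2 .
\]
Apply \eqref{eq:IM} to the Schwartz function $\eta_r*\nu_t$. After enlarging $C_*$, this gives
\[
\Big|\iint h^r\,d\nu_t\,d\nu_t\Big|\le C_*\iint g^\sharp\,d\nu_t\,d\nu_t .
\]
Multiply by $N$ and remove the diagonal terms, which are $O(r^{-2\de})$. We obtain
\[
\pm Q_t[h^r]\le C_*Q_t[g^\sharp]+Cr^{-2\de}.
\]
Finally put $w_\pm=C_*\omega\mp(h_\phi-h^r)$ off the diagonal. By \eqref{eq:short} these kernels have the stated bounds, and $\pm Q_t[h_\phi-h^r]=C_*Q_t[\omega]-Q_t[w_\pm]$. Adding the last two relations proves the lemma.
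\end{proof}

We now prove Theorem~\ref{thm:stress}(b). Fix $\alpha$ with $\max\{1,2\de\}<\alpha<2$ and set
\[
p=\frac{3\alpha-2}{2+\alpha},\qquad \beta=N^{\frac{2-\alpha}{2+\alpha}},\qquad \ep=\frac1{2\beta}.
\]
The exponent $p$ decreases to $p_\de$ as $\alpha$ decreases to $\max\{1,2\de\}$, so it suffices to prove the theorem for these $p$. The parameters satisfy
\begin{equation}\label{eq:param}
N\beta^{-2}=N^p,\qquad \beta\,\RR_{N/\beta}\le C\beta\,(N/\beta)^{2-2/\alpha}=CN^p .
\end{equation}

\paragraph{The reference density.} Let $\gamma$ be transported by $u$ from $\gamma_0=(2\pi)^{-1}\langle x\rangle^{-3}$, and let $\bar\theta=(1-\ep)\theta+\ep\gamma$. Lemma~\ref{lem:theta} gives
\[
|\nb^2\theta|+|\nb\gamma|+|\nb^2\gamma|\le C\gamma,\qquad |\nb\theta|^2\le C\theta\gamma .
\]
Since $\bar\theta\geq(\theta+\ep\gamma)/2$, the quantities in Lemma~\ref{lem:evol} obey
\begin{equation}\label{eq:ref}
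|\nb^2\bar\psi|\le C\beta,\qquad |q|=\frac{\ep|\nb^\perp\theta\cdot\nb\gamma|}{\bar\theta}\le C\sqrt\ep\,\gamma,\qquad \bar H(0)\le-N\log(1-\ep)\le\frac N\beta .
\end{equation}

\paragraph{The stress at a fixed time.} Because $\alpha>1$ and $\alpha>2\de$, there is $C_1\geq1$ such that
\[
\sup_x\int 2C_*\,\omega(x-y)\,\vt(y)\,dy\le C_1r^{2-\alpha}\qquad\text{for }\vt\in\{\theta_t,\gamma_t\},\ 0<r\le1 .
\]
Choose $r$ so that the right side equals $10^{-3}/\beta$. Then $r^{-2\de}\le r^{-\alpha}=CN^{\alpha/(2+\alpha)}\le CN^p$.

Let $w$ be one of the kernels $w_\pm$ of Lemma~\ref{lem:split}. From \eqref{eq:Q} and $\bar\theta-\theta=\ep(\gamma-\theta)$,
\[
|Q^{\theta_t}[w]-Q^{\bar\theta_t}[w]|\le4N\ep\cdot10^{-3}/\beta\le N^p .
\]
The kernel $\beta w$ satisfies the hypotheses of Theorem~\ref{thm:exp} for the density $\bar\theta_t$. By \eqref{eq:lower}, \eqref{eq:RN} and \eqref{eq:param},
\[
\E(Q_t[w])_-\le N^p+\beta^{-1}\big(\bar H(t)+C\beta^2\RR_{N/\beta}\big)\le\beta^{-1}\bar H(t)+CN^p .
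\]
Lemma~\ref{lem:split} now provides a constant $C_2$ such that, whenever $\|\nb^2\phi\|_{L^\infty}\le1$,
\[
\E|Q_t[h_\phi]|\le C_*E(t)+2\beta^{-1}\bar H(t)+C_2N^p .
\]
In particular the right side is nonnegative. Setting $\FF=C_*E+3\beta^{-1}\bar H+C_2N^p$, we have
\begin{equation}\label{eq:stressG}
\E|Q_t[h_\phi]|\le\|\nb^2\phi\|_{L^\infty}\FF(t),\qquad \beta^{-1}\bar H(t)\le\FF(t).
\end{equation}

\paragraph{Closing the estimate.} By \eqref{eq:ref} we have $\|g*q\|_{L^\infty}\le C\sqrt\ep$. Using \eqref{eq:pinsker} with $k=1$ and $\|\bar\theta-\theta\|_{L^1}\le2\ep$, we get
\[
N|\E\langle\nu_t,g*q\rangle|\le CN\sqrt\ep\,\Big(\sqrt{\bar H/N}+\ep\Big)\le C(\bar H+N\ep).
\]
Insert this bound, \eqref{eq:ref} and \eqref{eq:stressG} into \eqref{eq:E} and \eqref{eq:H}. The weight $\beta^{-1}$ cancels the size of $\nb^2\bar\psi$, and we are left with
\[
\FF(t)\le CN^p+C\int_0^t\FF(\tau)\,d\tau .
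\]
Thus $\FF\le CN^p$, and Theorem~\ref{thm:stress}(b) follows from \eqref{eq:stressG}.\qed

\section{Gaussian fluctuations}\label{sec:clt}

We now prove Theorem~\ref{thm:precise}, which contains Theorem~\ref{thm:clt}. Apply Lemma~\ref{lem:test} on $[0,t]$ with $\phi(\tau)=P_{\tau,t}\varphi$. The linear term vanishes, so
\[
\xi_N(t,\varphi)-\xi_N(0,P_{0,t}\varphi)=N^{-1/2}\int_0^tQ_\tau[h_{P_{\tau,t}\varphi}]\,d\tau .
\]
By Lemma~\ref{lem:dual} we have $P_{\tau,t}\varphi=\varphi+\int_\tau^t\phi_{\tau,s}\,ds$, where $\phi_{\tau,s}=P_{\tau,s}\LL_s\varphi$ satisfies $\|\phi_{\tau,s}\|_{C^2}\le C\|\varphi\|_{H^6}$. The map $\phi\mapsto Q_\tau[h_\phi]$ is linear and continuous on $C^2_b$. Hence the supremum in \eqref{eq:lin} is at most
\[
N^{-1/2}\int_0^T\Big(|Q_\tau[h_\varphi]|+\int_\tau^T|Q_\tau[h_{\phi_{\tau,s}}]|\,ds\Big)d\tau .
\]
Taking expectations and applying Theorem~\ref{thm:stress} proves \eqref{eq:lin}.

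If $\de<2/3$ then $\RR_N=o(\sqrt N)$, and if $\de<3/5$ then $p_\de<1/2$. So in the ranges of Theorem~\ref{thm:clt} we may take $\mathcal E_N=o(\sqrt N)$, and it remains to find the limit of
\[
\xi_N(0,P_{0,t}\varphi_j)=\frac1{\sqrt N}\sum_{i=1}^N\Big(P_{0,t}\varphi_j(x_i(0))-\int P_{0,t}\varphi_j\,\theta_0\Big).
\]
As functions of $t$, the summands are independent, identically distributed, centered and bounded in $H^1((0,T);\R^m)$. The central limit theorem in this Hilbert space, followed by the embedding into $C([0,T];\R^m)$, completes the proof.\qed

\section{Sharpness of the entropy bound for SQG}\label{sec:sharp}

In this section $\de=1/2$, so $g(z)=1/(2\pi|z|)$, and $\psi=\log\theta$. If $\tf\psi_0\equiv0$, then $\psi_0$ is a combination of $1,x_1,x_2,|x|^2$ and $\theta_0$ is a radial Gaussian. Such a density is a stationary solution, so $H\equiv0$ by Theorem~\ref{thm:entropy}.

Assume from now on that $M=\tf\psi_0(x_0)\neq0$ for some $x_0$. We show that nearby pairs of vortices develop a slight preference for one orientation, and that the effects of the dyadic scales add up.

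\subsection{The test statistic}

For unit vectors $e$, let $\Omega(e)=-M[e,e^\perp]/|M|$. In terms of the polar angle $a$ of $e$, this equals $\cos(2a-a_0)$ for some $a_0$. By \eqref{eq:hform} and continuity, there are a ball $B$ centered at $x_0$ of radius at most $1/2$, a time $t_0>0$ and a constant $c_1>0$ such that
\begin{equation}\label{eq:hlow}
\theta_\tau(x)\theta_\tau(y)\,h_{\psi_\tau}(x,y)\geq\frac{c_1}{|z|}\Big(\Omega(e)-\frac18\Big)\qquad\text{for }x,y\in B,\ \tau\le t_0 .
\end{equation}
Fix a nonzero $\chi\in C_c^\infty(B)$ with $\chi\geq0$. Fix a smooth $\chi_1:[0,\infty)\to[0,1]$ that vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. With $\rho=N^{-1/100}$ and $\ell=\log(1/\rho)$, define
\[
w(x,y)=\chi(x)\chi(y)\,\chi_1(|z|/\rho)\,\frac{1+\Omega(e)}{|z|}.
\]
This kernel is smooth, symmetric and nonnegative, and it vanishes near the diagonal. For large $N$ it satisfies
\[
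\|w\|_{L^2}^2\le C\ell,\qquad \|w\|_{C^j}\le C_j\rho^{-1-j},\qquad \sup_x\int w(x,y)\theta_\tau(y)\,dy\le C .
\]

Multiply \eqref{eq:hlow} by $w$ and integrate. In the resulting lower bound, replacing $\chi(y)$ by $\chi(x)\mathbf 1_{|z|\le1}$ costs $O(1)$. Since $\int_{S^1}(1+\Omega)(\Omega-\frac18)=\frac{3\pi}4$, there is $c_2>0$ such that
\begin{equation}\label{eq:corr}
\iint h_{\psi_\tau}\,w\ \theta_\tau\otimes\theta_\tau\geq c_2\ell-C\qquad\text{for }\tau\le t_0 .
\end{equation}

\subsection{The linearized evolution of the statistic}

Fix $t\in(0,t_0]$. Let $\tilde\chi$ be a smooth cutoff that equals $1$ on $B$ and is supported in the square of side $2\pi$ centered at $x_0$. Put $\varphi_m=\tilde\chi\, e^{im\cdot x}$ for $m\in\Z^2$. Expanding $w$ in a Fourier series gives
\[
w=\sum_{m,n}c_{mn}\,\varphi_m\otimes\varphi_n,\qquad \sum_{m,n}|c_{mn}|\langle m\rangle^9\langle n\rangle^9\le C\|w\|_{C^{23}}\le C\rho^{-24}.
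\]
We extend $P_{\tau,t}$ and $\xi_N$ to complex test functions by linearity and define
\[
w_\tau=\sum_{m,n}c_{mn}\,P_{\tau,t}\varphi_m\otimes P_{\tau,t}\varphi_n .
\]

For SQG we have $\LL=u\cdot\nb+A$, where $A\phi=-(-\Delta)^{-1/2}\operatorname{div}(\phi\,\nb^\perp\theta)$ is bounded on every $H^k$, $k\ge0$. Thus $w_\tau$ solves $\pr_\tau w_\tau+(\LL_x+\LL_y)w_\tau=0$ with $w_t=w$, and this equation propagates every $H^k(\R^4)$ norm. Because $u$ is bounded and Lipschitz,
\[
|u(x)\cdot\nb_xw+u(y)\cdot\nb_yw|\le C|z|^{-1}\mathbf 1_{|z|\geq\rho}\,\mathbf 1_{B\times B}.
\]
Hence $\|(\LL_x+\LL_y)w\|_{L^2}\le C\sqrt\ell$. Duhamel's formula and the embedding $H^3(\R^4)\subset L^\infty$ give
\begin{equation}\label{eq:wtau}
\|w_\tau-w\|_{L^2}\le Ct\sqrt\ell,\qquad \|w_\tau\|_{L^\infty}\le C\rho^{-4}.
\end{equation}

The operator $A$ can also be written as $A\phi(x)=\mathrm{p.v.}\int K(x-y)\cdot\nb\psi(y)\,\phi(y)\theta(y)\,dy$. So any two solutions $\phi_1,\phi_2$ of \eqref{eq:dual} that are bounded in every $H^k$ satisfy
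\[
\frac d{d\tau}\int\phi_1\phi_2\,\theta=-\int\theta\,(\phi_1A\phi_2+\phi_2A\phi_1)=2\iint h_\psi(x,y)\,\phi_1(x)\phi_2(y)\ \theta\otimes\theta .
\]
Summing over $m,n$ and using $w(x,x)=0$, we find
\[
D:=\int w_0(x,x)\,\theta_0(x)\,dx=-2\int_0^t\iint h_{\psi_\tau}\,w_\tau\ \theta_\tau\otimes\theta_\tau\,d\tau .
\]
We use the first bound in \eqref{eq:wtau} with Cauchy--Schwarz where $|z|\geq\rho^4$, and the second bound where $|z|<\rho^4$. Since $|h_\psi|\le C/|z|$, this yields
\[
\iint|h_{\psi_\tau}|\,|w_\tau-w|\ \theta_\tau\otimes\theta_\tau\le Ct\ell+C .
\]
Now decrease $t_0$, independently of $N$. By \eqref{eq:corr}, for all large $N$,
\begin{equation}\label{eq:D}
D\le-c_2t\ell .
\end{equation}

\subsection{Separating the two laws}

Since $w$ vanishes on the diagonal, $Q_t[w]=\sum c_{mn}\,\xi_N(t,\varphi_m)\,\xi_N(t,\varphi_n)$. We compare this with $Y=N\iint w_0\,d\nu_0\,d\nu_0$, where the diagonal is included. Let
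\[
R=\sum_m\langle m\rangle^{-9}\big|\xi_N(t,\varphi_m)-\xi_N(0,P_{0,t}\varphi_m)\big|,\qquad S=\sum_m\langle m\rangle^{-9}\big|\xi_N(0,P_{0,t}\varphi_m)\big| .
\]
Then $|Q_t[w]-Y|\le C\rho^{-24}R(R+2S)$. We have $\E S\le C$, and \eqref{eq:lin} gives $\E R\le CN^{-1/2}\log N$. Thus $Q_t[w]-Y\to0$ in probability.

Let $\tilde w_0$ be the double centering of $w_0$ with respect to $\theta_0$, so that $Y=\frac1N\sum_{i,j}\tilde w_0(x_i(0),x_j(0))$. By \eqref{eq:wtau}, the sum over $i\neq j$ has mean zero and variance at most $C\ell$. The sum over $i=j$ has mean
\[
D-\iint w_0\,\theta_0\otimes\theta_0=D+O(\sqrt\ell)
\]
and variance at most $C\rho^{-8}/N$. By \eqref{eq:D} and Chebyshev's inequality, the set of configurations
\[
\mathcal A=\big\{Q^{\theta_t}[w]\le-\tfrac12c_2t\ell\big\}
\]
has probability tending to $1$ under $f_N(t)$.

Under $\theta_t^{\otimes N}$, on the other hand, Theorem~\ref{thm:exp} applies to $\lambda w$ for all small $\lambda>0$. It gives
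\[
\theta_t^{\otimes N}(\mathcal A)\le\exp\big(1+C\lambda^2\ell-\tfrac12\lambda c_2t\ell\big).
\]
Taking $\lambda$ to be a small constant times $t$ bounds the right side by $\exp(1-c_3t^2\ell)$ with $c_3>0$. Since $\ell=\frac1{100}\log N$, Theorem~\ref{thm:sharp} now follows from \eqref{eq:event}.\qed

\appendix
\section{The mean-field equation and its linearization}

\subsection{Properties of the solution}

\begin{lem}\label{lem:theta}
The following hold uniformly for $t\in[0,T]$.
\begin{enumerate}
\item[(i)] The density $\theta_t$ is bounded in $\Sch$, and $\Psi$, $u$ and all their spatial derivatives are bounded.
\item[(ii)] If $\theta_0$ is log-regular, then $\nb^2\log\theta_t$ is bounded.
\item[(iii)] If $\gamma$ is transported by $u$ from $(2\pi)^{-1}\langle x\rangle^{-3}$, then $\gamma$ is comparable to $\langle x\rangle^{-3}$, and
\[
\theta+|\nb^2\theta|+|\nb\gamma|+|\nb^2\gamma|\le C\gamma,\qquad|\nb\theta|^2\le C\theta\gamma .
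\]
\end{enumerate}
\end{lem}

\begin{proof}
We have $|\hat u|=|\zeta|^{2\de-1}|\hat\theta|$, and $|\zeta|^{2\de-1}$ is locally square integrable. So $u$ and its derivatives are bounded. The inverse flow map therefore differs from the identity by a function that is bounded together with all its derivatives. This gives (i), and also all of (iii) except the last inequality.

For that inequality, Taylor's formula gives $0\le\theta(x)+\nb\theta(x)\cdot y+C\gamma(x)|y|^2$ for $|y|\le1$. Take $y$ opposite to $\nb\theta(x)$, of length $(\theta/(C\gamma))^{1/2}\le1$. At zeros of $\theta$ the gradient vanishes.

For (ii), split $g$ into a compactly supported part and a smooth part. In the formula $\nb^2u=g*\nb^2\nb^\perp\theta$, move one derivative onto the smooth part. This shows that $|\nb^2u|\le C\langle x\rangle^{-1}$. Since $\psi=\log\theta$ is transported, $|\nb\psi|\le C\langle x\rangle$. Hence
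\[
|(\pr_t+u\cdot\nb)\nb^2\psi|\le C|\nb u||\nb^2\psi|+C|\nb^2u||\nb\psi|\le C(|\nb^2\psi|+1),
\]
and Gr\"onwall's inequality along trajectories completes the proof.
\end{proof}

\subsection{The dual equation}

Let $\sigma=1-\de$. Let $\HH^k$ be the completion of $\Sch_0$ in the norm given by $\|\phi\|_{\HH^k}^2=\sum_{|a|\le k}\|\pr^a\phi\|_{\dot H^\sigma}^2$. This norm corresponds to the Fourier weight $|\zeta|^{2\sigma}\langle\zeta\rangle^{2k}$. Since $0<\sigma<1$, we have $H^{k+1}\subset\HH^k\subset C_b^{k-1}$ and $\|\nb\phi\|_{H^{k-1}}\le C\|\phi\|_{\HH^k}$ for $k\geq1$.

\begin{lem}\label{lem:dual}
The operator $\LL_\tau$ is bounded from $\HH^{k+2}$ to $\HH^k$. For $\varphi\in\bigcap_k\HH^k$ and $t\in[0,T]$, equation \eqref{eq:dual} has a unique solution $P_{\tau,t}\varphi$ in $\bigcap_kC^1([0,t];\HH^k)$ that equals $\varphi$ at $\tau=t$. It satisfies
\[
\|P_{\tau,t}\varphi\|_{\HH^k}\le C_k\|\varphi\|_{\HH^k},\qquad \pr_tP_{\tau,t}\varphi=P_{\tau,t}\LL_t\varphi .
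\]
\end{lem}

\begin{proof}
Let $b=\nb^\perp\theta$. If $\phi\in\HH^{k+2}$, then $u\cdot\nb\phi\in H^{k+1}$ and $b\cdot\nb\phi\in L^1\cap H^{k+1}$. This gives the first assertion. We claim that
\begin{equation}\label{eq:energy}
|\langle\phi,\LL\phi\rangle_{\HH^k}|\le C_k\|\phi\|_{\HH^k}^2\qquad\text{for }\phi\in\HH^{k+2}.
\end{equation}
By density we may take $\phi\in\Sch_0$. Let $f=\pr^a\phi$ with $|a|\le k$. Since $g*$ inverts $(-\Delta)^\sigma$ and $\int f\,b\cdot\nb f=0$,
\[
\langle f,\pr^a\LL\phi\rangle_{\dot H^\sigma}=\langle f,u\cdot\nb f\rangle_{\dot H^\sigma}+\langle f,[\pr^a,u\cdot\nb]\phi\rangle_{\dot H^\sigma}-\int f\,[\pr^a,b\cdot\nb]\phi .
\]
With $\vt=(-\Delta)^\sigma f$, the first term equals $-\iint h_\Psi\,\vt\otimes\vt$. By \eqref{eq:IM} it is at most $C\|f\|^2_{\dot H^\sigma}$ in absolute value.

The commutators vanish if $a=0$. Otherwise they are sums of terms $\pr^{a'}\phi$ with $1\le|a'|\le|a|$, multiplied by smooth coefficients with bounded derivatives. In that case $f$ and these terms are bounded in $H^\sigma$ by $C\|\phi\|_{\HH^k}$. This proves \eqref{eq:energy}.

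Let $\Pi_n$ be the Fourier projection onto $|\zeta|\le n$, which is orthogonal in every $\HH^k$. The ordinary differential equations $\pr_\tau\phi+\Pi_n\LL_\tau\Pi_n\phi=0$ with final datum $\Pi_n\varphi$ have solutions that are bounded in every $\HH^k$, uniformly in $n$, by \eqref{eq:energy}. A weak limit solves \eqref{eq:dual}, and \eqref{eq:energy} gives uniqueness and the stated bound. The formula for $\pr_tP_{\tau,t}$ follows by differentiating $P_{\tau,t'}=P_{\tau,t}P_{t,t'}$ at $t'=t$.
\end{proof}

\end{document}
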